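\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\title[Regularity of the jump set]{Regularity of the Jump Set for the $\sigma_2$-Loewner--Nirenberg Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

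\begin{abstract}
Let $u$ be a Lipschitz viscosity solution of the $\sigma_2$-Yamabe equation in the negative cone on a Riemannian manifold of dimension $n\ge3$. Such solutions arise in the $\sigma_2$-Loewner--Nirenberg problem, and their gradients can jump. We prove a partial regularity theorem for this free discontinuity. Through $\cH^{n-1}$-almost every point of non-differentiability there passes an embedded hypersurface, of class $W^{2,q}$ for all $q<\infty$, at every point of which $u$ fails to be differentiable. The jump points of a given size that lie on no such hypersurface form a set of Hausdorff dimension less than $n-1$. The hypersurfaces survive uniformly small perturbations of the solution, and they are minimal for the solution metric in a two-sided sense. No regularity of the singular set and no nondegeneracy of $u$ near it is assumed. The main step is an $\eps$-regularity theorem that turns an approximate jump at one scale into an exact one.
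\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth Riemannian manifold of dimension $n\ge3$ with Schouten tensor $A_g$. The Schouten tensor of $e^{2u}g$ is $-W[u]$, where
\[
W[u]:=\nabla^2u-du\otimes du+\tfrac12|du|^2g-A_g .
\]
With $\Gamma_2=\{\sigma_1>0,\ \sigma_2>0\}$ and $f$ positive and continuous, we consider
\begin{equation}\label{eq:main}
\sigma_2\bigl(g^{-1}W[u]\bigr)=fe^{4u},\qquad g^{-1}W[u]\in\Gamma_2 .
\end{equation}
Solutions are understood in the viscosity sense of Section~\ref{sec:prelim}. The $\sigma_2$-Loewner--Nirenberg problem asks for a solution with constant $f$ that tends to $+\infty$ at the boundary of $M$.

Hessian equations without gradient terms have small singular sets. For convex solutions of $\sigma_k(D^2u)=1$ the singular set is $\cH^{n-1}$-null, by Mooney \cite{Mooney} for $k=n$ and by Hu \cite{Hu} for all $k$. For $k=2$ it is empty for every admissible solution, by the estimate of Li and Wu \cite{LiWu}. In the conformal equation \eqref{eq:main}, singularities of codimension one do occur. Gonz\'alez, Li and Nguyen \cite{GLN} solved the $\sigma_k$-Loewner--Nirenberg problem on smooth bounded Euclidean domains in the class of locally Lipschitz functions; see \cite{DN1} for manifolds with boundary and \cite{GV} for the earlier estimates on closed manifolds. Li and Nguyen \cite{LN} found that on an annulus the gradient jumps across a sphere when $k\ge2$. Li, Nguyen and Xiong \cite{LNX} showed that differentiability fails whenever the boundary of the domain is disconnected. For regularity on convex domains, see \cite{Wu}.

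One therefore wants to know what the set of non-differentiability looks like. Duncan and Nguyen \cite{DN2} studied conformally flat solutions whose singular set is \emph{assumed} to be a smooth hypersurface, under regularity hypotheses on both sides. They derived an equation along the hypersurface and showed that it is minimal when $k=2$. We prove that the hypersurface exists near almost every point of non-differentiability, for every Lipschitz solution and every background metric.

Let $\cN(u)$ be the set where $u$ is not differentiable. We call $x$ a \emph{jump point} if there are covectors $P_+\ne P_-$ such that, in coordinates,
\begin{equation}\label{eq:wedge}
u(x+\xi)=u(x)+\max\{P_+\cdot\xi,\,P_-\cdot\xi\}+o(|\xi|).
\end{equation}
A \emph{crease} of $u$ is a graph $\{t=\phi(y)\}$ in a coordinate cylinder, with $(y,t)\in\R^{n-1}\times\R$, having two properties. First, $\phi$ and $\psi(y):=u(y,\phi(y))$ belong to $W^{2,q}_{\rm loc}$ for all $q<\infty$. Second, for some interval $I$ of positive length,
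\begin{equation}\label{eq:crease}
u(y,t)\ge\psi(y)+p\,(t-\phi(y))\qquad\text{in the cylinder, for all }p\in I.
\end{equation}
A crease is thus an embedded hypersurface of class $C^{1,\alpha}$ for all $\alpha<1$, and all of its points lie in $\cN(u)$.

\begin{theorem}[Partial regularity of the jump set]\label{thm:main}
Let $u$ be a locally Lipschitz viscosity solution of \eqref{eq:main}.
\begin{enumerate}
\item The set $\cN(u)$ is the union of countably many creases and an $\cH^{n-1}$-null set.
\item Let $K\subset M$ be compact and $a>0$. The jump points in $K$ with $|P_+-P_-|\ge a$ that lie on no crease form a set of Hausdorff dimension strictly less than $n-1$.
\item Let $\Sigma$ be a crease with unit normal $\nu$ and mean curvature $H=\operatorname{div}_\Sigma\nu$. At almost every point of $\Sigma$, the one-sided normal derivatives $u_\nu^\pm$ are the two roots of
\begin{equation}\label{eq:roots}
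\frac{n-1}2X^2+HX+\Delta_\Sigma u+\frac{n-3}2|\nabla^\Sigma u|^2-\tr_\Sigma A_g=0.
\end{equation}
In particular, the one-sided mean curvatures $H^\pm=e^{-u}\bigl(H+(n-1)u^\pm_\nu\bigr)$ of $\Sigma$ in the metric $e^{2u}g$ satisfy $H^++H^-=0$.
\end{enumerate}
\end{theorem}

The identity $H^++H^-=0$ is what we mean by minimality. Part (iii) carries the relation of \cite{DN2} over to creases. The main content is in (i) and (ii), which go beyond rectifiability: a rectifiable jump set could be a Cantor subset of positive measure in a hypersurface, and the theorem excludes this. The proof also shows that a small perturbation cannot smooth out a crease.

\begin{corollary}[Stability of creases]\label{cor:stable}
Let $u_j$ solve \eqref{eq:main} with metrics $g_j\to g$ in $C^\infty_{\rm loc}$ and with $f_j$ locally uniformly bounded. Suppose that the $u_j$ are locally uniformly Lipschitz and converge locally uniformly to $u$. If $x$ lies on a crease $\Sigma$ of $u$, then for large $j$ the functions $u_j$ have creases that converge to $\Sigma$ in $C^1$ in a fixed neighborhood of $x$.
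\end{corollary}

These results concern $k=2$ and the points where $u$ is not differentiable. We do not prove that creases are smooth, and we do not estimate the set of singular points at which $u$ is differentiable; see Section~\ref{sec:further}.

\subsection{Valley functions}\label{sec:valley}

Work in a coordinate cylinder $\ol B_\rho\times[-\rho,\rho]$, where $B_\rho\subset\R^{n-1}$ and $\rho\le1$. Assume that $|Du|\le L$ and $fe^{4u}\le\Lambda$ there. The \emph{valley function} of slope $p$ is
\[
m_p(y):=\min_{|t|\le\rho}\bigl(u(y,t)-pt\bigr).
\]
It is $L$-Lipschitz in $y$ and concave in $p$. We only use compact intervals $I$ such that
\begin{equation}\label{eq:H}
\text{for }p\in I\text{ and }y\in \ol B_\rho,\text{ every minimizer satisfies }|t|\le\rho/4.
\end{equation}
This forces $I\subset[-L,L]$. For $I=[\alpha,\beta]$ put $I^\delta=[\alpha+\delta,\beta-\delta]$, and define the \emph{thickness}
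\[
\Theta_I(y):=\max_{p\in I}\Bigl(m_p(y)-\frac{(\beta-p)m_\alpha(y)+(p-\alpha)m_\beta(y)}{\beta-\alpha}\Bigr).
\]
By concavity, $\Theta_I$ is nonnegative and increases with $I$. It vanishes at $y$ exactly when all slopes in $I$ support $u(y,\cdot)$ at one point. We say that $u$ is \emph{$h$-flat on $B_r(z)\times I$} if there are affine functions $\ell,\lambda$ of $y$ with
\begin{equation}\label{eq:flat}
|m_p(y)-\ell(y)+p\lambda(y)|\le h\qquad(y\in B_r(z),\ p\in I).
\end{equation}

Fix $a>0$. From now on, constants depend only on $n,L,\Lambda,a$ and bounds for $g$ in the chart, unless stated otherwise. They never depend on $\rho$. We set
\[
\gamma:=10^{-4}/n,\qquad \sigma:=\gamma/64 .
\]

\begin{theorem}[Thin valleys are creases]\label{thm:eps}
There is $c_*>0$ such that for every $\delta\in(0,a/4]$ there is $r_0(\delta)>0$ with the following property. Let $I$ satisfy \eqref{eq:H} and $|I|\ge2a$, and let $B_r(z)\subset B_\rho$ with $r\le r_0$. Assume that
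\[
u\text{ is }r^{2-\sigma}\text{-flat on }B_r(z)\times I,\qquad
\Theta_I\le\tfrac14c_*\delta r^2\ \text{ in }B_r(z).
\]
Then $\Theta_{I^{2\delta}}=0$ in $B_{r/2}(z)$. The common minimizers form a crease $\{t=\phi(y)\}$ over $B_{r/2}(z)$ with interval $I^{2\delta}$, and $\|D\phi\|_{C^{0,1-\sigma}(B_{r/4}(z))}\le C$.
\end{theorem}

\subsection{Main mechanism}

The proof has three steps.
\begin{enumerate}
\item In a flat region, $m_p$ almost satisfies
\[
-C\le\cL m_p\le-G(p),
\]
where $\cL$ is a constant-coefficient elliptic operator in $y$. The upper bound holds for an inf-convolution of $u$ and the lower bound for a mollification. A measure estimate shows that the two regularizations agree up to a power of the flatness.
\item The term $\frac12|du|^2g$ makes $G$ uniformly convex. The linear interpolation between $m_\alpha$ and $m_\beta$ is therefore a strict supersolution for intermediate slopes. As a result, a thickness that is small compared with $r^2$ is in fact $O(r^{2+3\sigma})$. Iterating this gain gives Theorem~\ref{thm:eps}.
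\item At a jump point, the flatness hypothesis of Theorem~\ref{thm:eps} holds at all small scales. If the thickness hypothesis fails at all of them, then the set of comparable jump points has a hole of definite relative size at each scale.
\end{enumerate}

Several ingredients have well-known origins. Reading a singular set from supporting slopes is the viewpoint of \cite{Mooney,Hu}. Minimizing a subsolution in one variable goes back to Kiselman \cite{Kiselman}. The measure estimate and the improvement of flatness are in the spirit of Savin \cite{Savin}. Steps (ii) and (iii) are modeled on nondegeneracy and porosity in the obstacle problem \cite{Caffarelli}. The convexity of $G$ expresses the failure of the Ma--Trudinger--Wang condition \cite{MTW}, which Loeper \cite{Loeper} identified as a source of discontinuities in optimal transport.

\subsection{Organization}

Section~\ref{sec:prelim} collects conventions and the rescaled viscosity inequalities. Step (i) is carried out in Section~\ref{sec:linear}, and step (ii) in Sections~\ref{sec:decay} and~\ref{sec:eps}. Section~\ref{sec:hausdorff} proves parts (i) and (ii) of Theorem~\ref{thm:main}, and Section~\ref{sec:minimal} proves part (iii). Section~\ref{sec:further} lists what remains open.

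\section{Preliminaries and external estimates}\label{sec:prelim}

\subsection{Viscosity convention}

We use only the following two consequences of the usual definition \cite{GLN,LN}. Here $\varphi\in C^2$, and everything is evaluated at the contact point.
\begin{itemize}[leftmargin=4em]
\item[(Sub)] If $\varphi$ touches $u$ from above, then $g^{-1}W[\varphi]\in\ol\Gamma_2$.
\item[(Super)] If $\varphi$ touches $u$ from below and $g^{-1}W[\varphi]\in\Gamma_2$, then $\sigma_2(g^{-1}W[\varphi])\le\Lambda$.
\end{itemize}
In both cases $|D\varphi|\le L$. Since $2\sigma_2(W)=(\tr W)^2-|W|^2$, every $W\in\ol\Gamma_2$ satisfies $|W|\le\tr W$. Hence its trace on every hyperplane is nonnegative. In coordinates we write $W[\varphi]=D^2\varphi+A(x,D\varphi)$, with $A$ smooth and quadratic in $D\varphi$.

\subsection{Standard tools}

Let $(b^{ij})\ge0$ be smooth. By Ishii's theorem \cite{Ishii}, a continuous viscosity subsolution of $b^{ij}w_{ij}\ge-C$ is also a distributional subsolution. We use the Harnack, gradient, weak type $(1,1)$ and interior $W^{2,q}$ estimates for linear equations \cite[Chapters~3 and~9]{GT}.

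We also use that porous sets are small. Suppose that $E\subset\R^{n-1}$ and that, for each $y\in E$ and $r<r_1$, the set $B_r(y)\setminus E$ contains a ball of radius $cr$. Then $\dim_\cH E\le n-1-\beta$, with $\beta>0$ depending only on $n$ and $c$. Indeed, for a suitable $N=N(n,c)$, every small cube has one of its $N^{n-1}$ congruent subcubes disjoint from $E$.

\begin{lemma}\label{lem:BV}
$\cH^{n-1}$-almost every point of $\cN(u)$ is a jump point.
\end{lemma}

\begin{proof}
Let $S$ be a small constant symmetric matrix. By (Sub) and $|W|\le\tr W$, we have $(g^{ij}-S^{ij})u_{ij}\ge-C$ locally, in the viscosity sense and hence in distributions. Taking differences shows that $Du\in BV_{\rm loc}$. By the Federer--Vol'pert theorem \cite[Theorem~3.78]{AFP}, at $\cH^{n-1}$-almost every $x$ the map $Du$ has an approximate limit or an approximate jump. The equi-Lipschitz functions $r^{-1}(u(x+r\xi)-u(x))$ then converge locally uniformly. In the first case the limit is linear, so $u$ is differentiable at $x$. In the second case the limit is linear on each of two half-spaces and satisfies $g^{ij}(x)w_{ij}\ge0$. This gives \eqref{eq:wedge}.
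\end{proof}

\subsection{Anisotropic rescaling}\label{sec:rescale}

Let $B_r(z)\subset B_\rho$ and $r^2\le h\le r$. Let $\ell,\lambda$ be affine, with $|D\ell|+|D\lambda|\le C$ and $|\lambda|\le\rho/2$ on $B_r(z)$. Put
\[
\eps:=h/r\ge r,\qquad\tau:=r^2/h\le1 .
\]
For $|y|\le1$ and $|s|\le1/(2\eps)$, define
\[
X(y,s):=\bigl(z+ry,\ \lambda(z+ry)+hs\bigr),\qquad
U(y,s):=\frac{u(X(y,s))-\ell(z+ry)}h .
\]
Then $|U_s|\le L$. For $\theta\in\R^{n-1}$ with $|\theta|\le\eps^{-1/3}$, set
\[
\partial_i^\theta:=\partial_{y_i}+\theta_i\partial_s,\qquad
E_i^\theta:=e_i+(\partial_i\lambda+\eps\theta_i)e_n\qquad(1\le i\le n-1).
\]
Let $(a_\theta^{ij})(y,s)$ be the inverse of the matrix $g(E_i^\theta,E_j^\theta)$ at $X(y,s)$, and let $a^{ij}:=a_0^{ij}(0,0)$. Since $r\le\eps$,
\begin{equation}\label{eq:coeff}
\|a_\theta^{ij}-a^{ij}\|_{C^2}\le C\eps(1+|\theta|).
\end{equation}
Define $\cL^\theta:=a^{ij}\partial^\theta_i\partial_j^\theta$, $\cL:=\cL^0$, and
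\[
G(p):=a^{ij}A\bigl(X(0,0),\,d\ell+p(dt-d\lambda)\bigr)(E^0_i,E^0_j).
\]
The covector $dt-d\lambda$ annihilates each $E_i^0$. Hence $G$ is a quadratic polynomial with bounded coefficients, and
\begin{equation}\label{eq:G}
\tfrac12G''=\tfrac{n-1}2|dt-d\lambda|_g^2\ge c_0>0 .
\end{equation}

\begin{lemma}[Rescaled viscosity inequalities]\label{lem:tests}
For small $\eps$ the following hold.
\begin{enumerate}
\item $a_\theta^{ij}\partial_i^\theta\partial_j^\theta U\ge-C\tau$ in distributions.
\item If $\Phi$ touches $U$ from above and $|\theta|\le C$, then at the contact point
\[
\cL^\theta\Phi+\tau G(\Phi_s)\ge-C\eps\Bigl(1+|D\Phi|+\max_{i,j}|\partial_i^\theta\partial_j^\theta\Phi|\Bigr).
\]
\item Suppose that $\Phi_1(y)+ps+\sqrt\eps\,s^2$ touches $U$ from below at a point where $|s|$, $|D\Phi_1|$ and $|D^2\Phi_1|$ are at most $C\eps^{-1/4}$. Then $\cL\Phi_1+\tau G(p)\le C\eps^{1/4}$ there.
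\end{enumerate}
\end{lemma}

\begin{proof}
A test function $\Phi$ for $U$ corresponds to the test function $\varphi=\ell+h\,\Phi\circ X^{-1}$ for $u$, and
\[
d\varphi=d\ell+\Phi_s(dt-d\lambda)+\eps\,\Phi_{y_i}dy^i,\qquad
\tau D^2\varphi(E_i^\theta,E_j^\theta)=\partial_i^\theta\partial_j^\theta\Phi .
\]
For an upper test, the trace of $W[\varphi]$ on the span of the $E_i^\theta$ is nonnegative:
\[
a_\theta^{ij}\bigl(\partial_i^\theta\partial_j^\theta\Phi+\tau A(X,d\varphi)(E_i^\theta,E_j^\theta)\bigr)\ge0 .
\]
This gives (i) by Ishii's theorem, and (ii) by \eqref{eq:coeff}.

In (iii), $\tau W[\varphi]$ is the sum of $2\eps^{-3/2}(dt-d\lambda)^2$ and a form of norm at most $C\eps^{-1/4}$. So its full trace is positive. Let $T$ be its trace on $\ker(dt-d\lambda)$. If $T>0$, then
\[
\sigma_2(\tau g^{-1}W[\varphi])\ge c\eps^{-3/2}T-C\eps^{-1/2}.
\]
Thus (Super) forces $T\le C\eps$. Finally, $|T-\cL\Phi_1-\tau G(p)|\le C\eps^{1/4}$.
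\end{proof}

Let $\omega_b$ be a smooth nonnegative mollifier in $y$ at scale $b$ that is radial in linear coordinates in which $\cL=\Delta$.

\begin{lemma}[Mean value inequality]\label{lem:mean}
If $|U(\cdot,s)|\le S$ in $B_1$, then for small $b$
\[
U(\cdot,s)\le U(\cdot,s)*\omega_b+Cb^2+C\eps S\qquad\text{in }B_{7/8}.
\]
\end{lemma}

\begin{proof}
By continuity, Lemma~\ref{lem:tests}(i) with $\theta=0$ holds on each slice. Thus $w=U(\cdot,s)$ satisfies $\tilde a^{ij}w_{ij}\ge-C$, where $\tilde a=a_0(\cdot,s)$. Translate the point in question to the origin. Replacing $(a^{ij})$ by $\tilde a(0)$ changes $\omega_b$ by $O(\eps)$ in $L^1$, so we may assume that $\tilde a(0)$ is the identity and $\omega$ is radial.

Let $\Psi\ge0$ be smooth and compactly supported with $D\Psi=-y\,\omega_1$, and put $\Psi_b=b^{1-n}\Psi(\cdot/b)$. Then $\partial_b\omega_b=b\Delta\Psi_b$. By \eqref{eq:coeff}, $\|\partial_{ij}((\tilde a^{ij}-\delta^{ij})\Psi_b)\|_{L^1}\le C\eps/b$. Therefore
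\[
\frac d{db}\int w\,\omega_b\ge-Cb-C\eps S,
\]
and we integrate from $0$ to $b$.
\end{proof}

\section{Valley functions almost solve a linear equation}\label{sec:linear}

Throughout Sections~\ref{sec:linear} and~\ref{sec:decay} we assume that $I$ satisfies \eqref{eq:H}, that $|I|\ge a$, and that
\begin{equation}\label{eq:standing}
u\text{ is $h$-flat on }B_r(z)\times I,\qquad r^2\le h\le\eps_0r,\qquad
e:=\eps^\gamma\le\delta\le a/4 .
\end{equation}
Here $\eps=h/r$, and $\eps_0$ is a small constant.

Let $\ell,\lambda$ be as in \eqref{eq:flat}. Their gradients are bounded because $m_p$ is Lipschitz and $h\le r$. By \eqref{eq:H}, $|\lambda|\le\rho/4+2h/a\le\rho/2$. So Section~\ref{sec:rescale} applies. Put
\[
M_p(y):=h^{-1}(m_p-\ell+p\lambda)(z+ry)=\min_s\bigl(U(y,s)-ps\bigr),
\]
where $s$ ranges over the whole vertical segment. We have $|M_p|\le1$ for $p\in I$. Using the slopes $p\pm\delta$, we obtain
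\begin{equation}\label{eq:coercive}
U(y,s)-ps\ge\delta|s|-1\qquad(p\in I^\delta).
\end{equation}
In the same way, the minimizers for the midpoint of $I$ satisfy $|s|\le4/a$. Hence $|U|\le C(1+|s|)$. We set
\[
\kappa:=\eps^{1/100},\qquad S:=\kappa^{-1/50},
\]
and note that $\delta S\ge\kappa^{-1/100}$ is large.

\begin{proposition}[Linear approximation]\label{prop:linear}
Assume \eqref{eq:standing}.
\begin{enumerate}
\item For each $p\in I^\delta$ there is a smooth function $N_p$ on $\ol B_{1/2}$ with
\begin{gather*}
|M_p-N_p|\le e,\qquad|DN_p|\le C,\qquad|D^2N_p|\le\eps^{-1/2},\\
-C\tau-e\le\cL N_p\le-\tau G(p)+e .
\end{gather*}
\item There is a smooth function $V$ on $\ol B_{1/2}\times[-S,S]$, convex in $s$, with
\[
U\le V+e,\qquad\Bigl|\min_{|s|\le S}\bigl(V(y,s)-ps\bigr)-M_p(y)\Bigr|\le e\quad(p\in I^\delta).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $p\in I^\delta$.

\smallskip\noindent\emph{Step 1: a supersolution below $M_p$.}
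Let $K=\eps^{-1/4}$. For $y\in B_{7/8}$ define
\[
\ul M(y):=\min_{|y'|\le1,\ |s|\le S}\Bigl(U(y',s)-ps-\sqrt\eps\,s^2+\frac K2|y-y'|^2\Bigr).
\]
Then $-2\le\ul M\le M_p$, and $\ul M-\frac K2|y|^2$ is concave. By \eqref{eq:coercive}, every minimizer satisfies $|s|\le3/\delta<S$ and $|y-y'|\le\sqrt{6/K}$.

Suppose that $\ul M$ is twice differentiable at $y$, and let $(y',s)$ be a minimizer. Then
\[
y'=\pi(y):=y-K^{-1}D\ul M(y).
\]
Moreover, up to an additive constant, the function $(y'',s'')\mapsto\ul M(y''+y-y')+ps''+\sqrt\eps\,(s'')^2$ touches $U$ from below at $(y',s)$. If $\cL\ul M(y)+\tau G(p)>0$, then the bound $D^2\ul M\le K$ gives $|D^2\ul M(y)|\le CK$. We may then apply Lemma~\ref{lem:tests}(iii) to the Taylor polynomial of $\ul M$, with its Hessian slightly decreased. Thus
\begin{equation}\label{eq:lower}
\cL\ul M\le-\tau G(p)+\kappa\qquad\text{in }B_{7/8}
\end{equation}
almost everywhere. By semiconcavity, \eqref{eq:lower} also holds in distributions.

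In particular, $\cL\ul M$ is a measure of bounded total variation in $B_{13/16}$. Let $E$ be the set of points of $B_{3/4}$ at which $\ul M$ is twice differentiable with $|D^2\ul M|\le\sqrt K$. The weak type $(1,1)$ estimate gives $|B_{3/4}\setminus E|\le CK^{-1/2}$. The map $\pi$ is the gradient of a convex function whose Hessian on $E$ is $\mathrm{Id}+O(K^{-1/2})$. So $\pi$ is injective on $E$, with Jacobian $1+O(K^{-1/2})$. It moves points by at most $CK^{-1/2}$. Hence $|\pi(E)\,\triangle\,B_{3/4}|\le CK^{-1/2}$. Since $M_p(\pi(y))\le\ul M(y)+\sqrt\eps S^2$, the area formula gives
\[
\int_{B_{3/4}}M_p\le\int_{B_{3/4}}\ul M+CK^{-1/2}.
\]
Together with $\ul M\le M_p$, this yields
\begin{equation}\label{eq:lowerL1}
\|M_p-\ul M\|_{L^1(B_{3/4})}\le\kappa .
\end{equation}

\smallskip\noindent\emph{Step 2: a subsolution above $M_p$.}
Let $\tilde U$ be the convolution of $U$ with $\omega_\kappa$ in $y$ and with an even mollifier at scale $\kappa$ in $s$. By Lemma~\ref{lem:tests}(i) and \eqref{eq:coeff},
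\begin{equation}\label{eq:mollified}
\cL^\theta\tilde U\ge-C\tau-C\eps(1+|\theta|)^3\kappa^{-2}S\qquad\text{on }B_{7/8}\times[-S,S].
\end{equation}
Add these inequalities for $\theta$ and $-\theta$ with $|\theta|=\eps^{-1/3}$. Since $|D_y^2\tilde U|\le CS\kappa^{-2}$, we get $\tilde U_{ss}\ge-CS\kappa^{-2}\eps^{2/3}\ge-\kappa$. Set
\[
V:=\tilde U+\kappa s^2,\qquad \ol M(y):=\min_{|s|\le S}\bigl(V(y,s)-ps\bigr).
\]
Then $V_{ss}\ge\kappa$ and $|D_yV_s|\le C/\kappa$. The function $V$ also satisfies \eqref{eq:coercive}, and $V(y,0)\le C$. So the minimizer $s(y)$ is interior, unique and smooth, and $\theta=Ds(y)$ satisfies $|\theta|\le C\kappa^{-2}$. For this $\theta$ we have $\partial_{ij}\ol M=\partial_i^\theta\partial_j^\theta V$. Hence \eqref{eq:mollified} gives
\begin{equation}\label{eq:upper}
\cL\ol M\ge-C\tau-\kappa\qquad\text{in }B_{7/8}.
\end{equation}
Lemma~\ref{lem:mean} gives $U\le V+C\kappa$, and therefore $M_p\le\ol M+C\kappa$.

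For fixed $|s|\le S$, Lemma~\ref{lem:tests}(i) and the Caccioppoli inequality give $\|D_yU(\cdot,s)\|_{L^2(B_{7/8})}\le CS$. Thus $\|(V-U)(\cdot,s)\|_{L^1(B_{3/4})}\le C\kappa S^2$. Both $U$ and $V$ are $C$-Lipschitz in $s$. Summing over a $\sqrt\kappa$-net in $[-S,S]$, we find
\begin{equation}\label{eq:upperL1}
\|\ol M-M_p\|_{L^1(B_{3/4})}\le\int_{B_{3/4}}\sup_{|s|\le S}|V-U|\,dy\le CS^3\sqrt\kappa\le\kappa^{1/3}.
\end{equation}

\smallskip\noindent\emph{Step 3: the two regularizations are uniformly close.}
By \eqref{eq:lower}, \eqref{eq:lowerL1}, \eqref{eq:upper} and \eqref{eq:upperL1}, the function $w=\ol M-\ul M$ satisfies $\cL w\ge-C$ and $\|w\|_{L^1(B_{3/4})}\le2\kappa^{1/3}$. Define $b$ by $b^{n+1}=\kappa^{1/3}$. The mean value inequality at scale $b$ gives $w\le Cb^2$ in $B_{5/8}$. Since $\ul M\le M_p\le\ol M+C\kappa$, it follows that
\begin{equation}\label{eq:sandwich}
|M_p-\ul M|+|M_p-\ol M|\le Cb^2\qquad\text{in }B_{5/8}.
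\end{equation}
We have $b=\eps^{1/(300(n+1))}$, so $Cb\le e$ for small $\eps$. This proves (ii), because $V$ does not depend on $p$.

Set $N_p:=M_p*\omega_{\sqrt b}$, so that $|D^2N_p|\le C/b$. By \eqref{eq:lower}, \eqref{eq:upper} and \eqref{eq:sandwich},
\[
-C\tau-Cb\le\cL N_p\le-\tau G(p)+Cb\qquad\text{in }B_{9/16}.
\]
The interior gradient estimate gives $|DN_p|\le C$ in $\ol B_{1/2}$. Finally, the mean value inequalities give $\ul M\ge\ul M*\omega_{\sqrt b}-Cb$ and $\ol M\le\ol M*\omega_{\sqrt b}+Cb$. With \eqref{eq:sandwich}, these imply $|M_p-N_p|\le Cb$.
\end{proof}

\section{Decay of flatness and of thickness}\label{sec:decay}

Write $I^\delta=[\alpha,\beta]$. For a quantity depending on $p$, a hat denotes the affine function of $p$ that agrees with it at $\alpha$ and $\beta$. Thus
\[
\Theta_{I^\delta}(z+ry)=h\max_{p\in I^\delta}\bigl(M_p(y)-\widehat M_p(y)\bigr).
\]

\begin{lemma}[Improvement of flatness]\label{lem:flat}
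Assume \eqref{eq:standing} and $\Theta_I(z)\le r^2$.
\begin{enumerate}
\item For $y,y'\in B_{r/4}(z)$,
\[
|\Theta_{I^\delta}(y)-\Theta_{I^\delta}(y')|\le C(r^2+eh)\frac{|y-y'|}r+4eh .
\]
\item For $0<\mu\le1/4$, the function $u$ is $C_1(\mu^2h+r^2+eh)$-flat on $B_{\mu r}(z)\times I^\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in I^\delta$ let $w=N_p-\widehat N_p+2e$. By concavity in $p$ and Proposition~\ref{prop:linear},
\[
w\ge0,\qquad|\cL w|\le C(\tau+e),\qquad w(0)\le\tau+4e .
\]
The Harnack inequality and the gradient estimate give $w+|Dw|\le C(\tau+e)$ in $B_{1/4}$. This proves (i). It also shows that $|M_p-\widehat N_p|\le C(\tau+e)$ in $B_{1/4}$.

Each of $N_\alpha,N_\beta$ is within $C(\tau+e)$ of its $\cL$-harmonic replacement in $B_{1/2}$, which is bounded by $2$. So each is within $C(\mu^2+\tau+e)$ of an affine function in $B_\mu$. Interpolating these two affine functions in $p$ proves (ii).
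\end{proof}

The next lemma is the step of the iteration that uses the sign in \eqref{eq:G}.

\begin{lemma}[Collapse of a thin valley]\label{lem:collapse}
There is $c_*\in(0,1/a)$ with the following property. Assume \eqref{eq:standing} and $\Theta_I\le c_*\delta r^2$ in $B_r(z)$. Then
\[
\Theta_{I^\delta}\le Ce^{1/8}h\qquad\text{in }B_{r/8}(z).
\]
\end{lemma}

\begin{proof}
Put $\eta=e^{1/8}$ and $\chi(p)=(p-\alpha)(\beta-p)$.

\smallskip\noindent\emph{Step 1: the barrier.}
The difference between $M_p$ and its chord over $I$ is concave in $p$ and takes values in $[0,c_*\delta\tau]$. Its slope on $I^\delta$ is therefore at most $c_*\tau$ in absolute value. Hence
\begin{equation}\label{eq:initial}
M_p-\widehat M_p\le2c_*\tau\min\{p-\alpha,\beta-p\}\le Cc_*\tau\chi(p)\qquad(p\in I^\delta).
\end{equation}
Fix $\bar y\in B_{1/8}$. Let $\zeta(y)=\eta+c_1\tau|y-\bar y|^2$, with $c_1>0$ chosen so that $\cL\zeta\le c_0\tau$. For $p\in\R$ and $y\in\ol B_{1/2}$, define
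\[
\varphi(p,y):=\widehat N_p(y)+\zeta(y)\chi(p)+\eta(1-|y|^2).
\]
By \eqref{eq:G}, $\widehat G-G\ge c_0\chi$ on $I^\delta$. Proposition~\ref{prop:linear}(i) gives $\cL\widehat N_p\le-\tau\widehat G(p)+e$ there. Consequently
\begin{equation}\label{eq:strict}
\cL\varphi(p,\cdot)+\tau G(p)\le-c\eta\qquad(p\in I^\delta).
\end{equation}
If $c_*$ is small compared with $c_1$, then \eqref{eq:initial} gives, on $I^\delta\times\ol B_{1/2}$,
\begin{equation}\label{eq:boundary}
M_p(y)-\varphi(p,y)\le-\eta/2\qquad\text{whenever }p\in\{\alpha,\beta\}\text{ or }|y-\bar y|\ge\tfrac18 .
\end{equation}

We claim that $M_p\le\varphi(p,\cdot)$ on $I^\delta\times\ol B_{1/2}$. At $\bar y$ the claim gives $M_p-\widehat M_p\le C\eta$, which proves the lemma. Suppose instead that $M_p(y)-\varphi(p,y)$ has a positive maximum $d$, attained at $(p_0,y_0)$. By \eqref{eq:boundary}, $p_0\in(\alpha,\beta)$ and $y_0\in B_{1/4}$.

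\smallskip\noindent\emph{Step 2: passing from $M_p$ to $U$.}
Since $\varphi_{pp}=-2\zeta\le-2\eta$, the function
\[
\Phi(y,s):=\max_{p\in\R}\bigl(ps+\varphi(p,y)\bigr)
\]
is smooth. The maximum is attained at
\[
P(y,s)=p_0+\frac{s+\varphi_p(p_0,y)}{2\zeta(y)} .
\]
Let $s_0=-\varphi_p(p_0,y_0)$, so that $|s_0|\le C$ and $P(y_0,s_0)=p_0$. Let $\varrho$ denote the distance from $(y,s)$ to $(y_0,s_0)$. Since $|D_y\varphi_p(p_0,\cdot)|\le C$,
\begin{equation}\label{eq:P}
|P-p_0|\le C\varrho/\eta .
\end{equation}
In particular, $D\Phi=(D_y\varphi(P,y),P)$ is bounded where $\varrho\le\eta$. Let $Q=\{\varrho\le c_2\eta\}$, with $c_2$ small. We show that
\begin{equation}\label{eq:almost}
U\le\Phi+d+2e\ \text{ in }Q,\qquad U(y_0,s_0)\ge\Phi(y_0,s_0)+d .
\end{equation}

The second inequality follows from $U(y_0,s_0)\ge p_0s_0+M_{p_0}(y_0)$. For the first, fix $(y,s)\in Q$ and let $p=V_s(y,s)$. The concave function
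\[
F(q):=qs+\min_{|s'|\le S}\bigl(V(y,s')-qs'\bigr)
\]
attains its maximum $V(y,s)$ at $q=p$. If $p\in I^\delta$, Proposition~\ref{prop:linear}(ii) gives
\[
U(y,s)\le F(p)+e\le ps+M_p(y)+2e\le\Phi(y,s)+d+2e .
\]
If $p>\beta$, then concavity gives $F(\beta)\ge F(p_0)$. On the other hand, \eqref{eq:boundary} gives
\[
F(\beta)\le\beta s+\varphi(\beta,y)-\eta/2+e\le\Phi(y,s)-\eta/2+e .
\]
Since $M_{p_0}$ is within $e$ of a $C$-Lipschitz function, we also have
\[
F(p_0)\ge p_0s_0+M_{p_0}(y_0)-Cc_2\eta-3e\ge\Phi(y,s)-Cc_2\eta-3e .
\]
For small $c_2$ these inequalities are incompatible. The case $p<\alpha$ is excluded in the same way. This proves \eqref{eq:almost}.

\smallskip\noindent\emph{Step 3: the viscosity test.}
By \eqref{eq:almost}, the function $U-\Phi-\eta^2\varrho^2$ attains its maximum over $Q$ at a point with $\eta^2\varrho^2\le2e=2\eta^8$. Thus $\varrho\le2\eta^3$, the point is interior, and $|P-p_0|\le C\eta^2$ by \eqref{eq:P}. At this point take $\theta=-D_y\varphi_p(P,y)$, which is bounded. Differentiating $s+\varphi_p(P,y)=0$ shows that $\partial_i^\theta P=0$ there. Hence $\partial_i^\theta\partial_j^\theta\Phi=\varphi_{y_iy_j}(P,y)$. Lemma~\ref{lem:tests}(ii), applied to $\Phi+\eta^2\varrho^2$, gives
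\[
(\cL\varphi)(P,y)+\tau G(P)\ge-C\eta^2-C\eps^{1/2}\ge-C\eta^2 .
\]
The left side is a quadratic polynomial in $P$ with bounded coefficients, because $\cL N_\alpha$ and $\cL N_\beta$ are bounded. Replacing $P$ by $p_0$ changes it by $O(\eta^2)$. This contradicts \eqref{eq:strict} when $\eps_0$ is small.
\end{proof}

\section{Thin valleys are creases}\label{sec:eps}

With $C_1$ as in Lemma~\ref{lem:flat}, fix $\mu\le1/8$ such that
\begin{equation}\label{eq:mu}
C_1\mu^2\le\tfrac12\mu^{2-\sigma/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Fix $y\in B_{r/2}(z)$. Put
\[
r_j=\mu^jr/2,\qquad h_j=4r_j^{2-\sigma},\qquad e_j=(h_j/r_j)^\gamma .
\]
Let $\delta_0=\delta$ and $\delta_j=r_j^\sigma$ for $j\ge1$. Let $I_0=I$ and $I_{j+1}=I_j^{\delta_j}$. Our choice of $\sigma$ gives $e_j^{1/8}\le Cr_j^{4\sigma}$. If $r$ is small depending on $\delta$, then $e_j\le\delta_j$ and $\sum_{j\ge1}\delta_j\le\delta$. So $I_j\supset I^{2\delta}$ and $|I_j|\ge a$. We claim that, for all $j$,
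\begin{equation}\label{eq:induction}
u\text{ is $h_j$-flat on }B_{r_j}(y)\times I_j,\qquad
\Theta_{I_j}\le c_*\delta_jr_j^2\ \text{ in }B_{r_j}(y).
\end{equation}
For $j=0$ this follows from the hypothesis. Assume it for $j$. Lemma~\ref{lem:flat}(ii) and \eqref{eq:mu} give the flatness
\[
C_1(\mu^2h_j+r_j^2+e_jh_j)\le h_{j+1}
\]
on $B_{r_{j+1}}(y)\times I_{j+1}$. Lemma~\ref{lem:collapse} gives
\[
\Theta_{I_{j+1}}\le Cr_j^{2+3\sigma}\le c_*r_{j+1}^{2+\sigma}\qquad\text{in }B_{r_{j+1}}(y).
\]
Both inequalities hold for all $j$ once $r$ is small. This proves \eqref{eq:induction}.

Letting $j\to\infty$, we get $\Theta_{I^{2\delta}}=0$ in $B_{r/2}(z)$. So $m_p=\psi-p\phi$ there for $p\in I^{2\delta}$, with $\psi$ and $\phi$ Lipschitz. This is \eqref{eq:crease}. If $t$ minimizes $u(y,t)-pt$ for an interior slope $p$, then $-t=\partial_pm_p(y)=-\phi(y)$. Thus $\psi(y)=u(y,\phi(y))$.

It remains to prove the regularity. Let $\ell_{y,j},\lambda_{y,j}$ be the affine functions in \eqref{eq:induction}. Then
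\[
|\phi-\lambda_{y,j}|+|\psi-\ell_{y,j}|\le Ch_j\qquad\text{in }B_{r_j}(y)\cap B_{r/2}(z).
\]
By Campanato's criterion, $\phi$ and $\psi$ are locally $C^{1,1-\sigma}$, with the stated bound for $D\phi$. Moreover $|D\lambda_{y,j}-D\phi(y)|\le Cr_j^{1-\sigma}$.

Let $(\mathfrak a^{ik}(y))$ be the inverse of the metric induced on the graph of $\phi$. It is H\"older continuous. It differs by at most $Cr_j^{1-\sigma}$ from the matrix $(a^{ik}_{y,j})$ of the operator $\cL$ associated with $B_{r_j}(y)$. Fix $p\in I^{2\delta}$, and let $m^{(j)}$ be a standard mollification of $m_p$ at scale $r_j/4$. Flatness and Proposition~\ref{prop:linear}(i) give
\[
|D^2m^{(j)}(y)|\le Cr_j^{-\sigma},\qquad
|a_{y,j}^{ik}\partial_{ik}m^{(j)}(y)|\le C+Ce_jr_j^{-\sigma}\le C .
\]
Hence $|\mathfrak a^{ik}\partial_{ik}m^{(j)}|\le C$ in $B_{r/2}(z)$. The interior $W^{2,q}$ estimates are therefore uniform in $j$, and $m_p\in W^{2,q}_{\rm loc}$ for all $q<\infty$. Taking two values of $p$, we get the same for $\phi$ and $\psi$.
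\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
Center the coordinates of the crease at $x$. After a linear shear and a decrease of $\rho$, we may assume that $|\phi|\le\rho/8$ on $\ol B_\rho$. Let $I$ be a compact interval inside the interior of the interval in \eqref{eq:crease}, and let $a=|I|/2$ and $\delta=a/4$. For $u$ we have $m_p=\psi-p\phi$ and $\Theta_I=0$. Since $\phi,\psi\in C^{1,1-\sigma/2}$, the function $u$ is $\frac12r^{2-\sigma}$-flat on $B_r\times I$ for some $r\le r_0$.

The valley functions of $u_j$ converge uniformly to those of $u$, and their minimizers converge uniformly to $\phi$. So Theorem~\ref{thm:eps} applies to $u_j$ for large $j$, with constants independent of $j$. Its H\"older bound for the gradient improves the convergence of the graphs to $C^1$.
\end{proof}

\section{The Hausdorff bound for irregular jump points}\label{sec:hausdorff}

Fix a relatively compact chart. We call a jump point \emph{horizontal} if, in coordinates translated to that point, \eqref{eq:wedge} reads
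\begin{equation}\label{eq:horizontal}
u(y,t)=\ell_0(y)+\max_{p\in[p_-,p_+]}p\,(t-\lambda_0(y))+o(|y|+|t|),
\end{equation}
with $p_-<p_+$, $\ell_0$ affine, and $\lambda_0$ linear with $|D\lambda_0|<1/8$. Every jump point is horizontal for one of finitely many rotations of the chart.

\begin{proposition}\label{prop:porous}
Let $0<\delta\le a/4$, and let $I$ be a compact interval with $|I|\ge3a$. Let $J_I$ be the set of horizontal jump points with $I\subset(p_-,p_+)$. There is $\beta>0$, depending on $\delta$ but not on $I$, such that countably many creases with interval $I^{4\delta}$ cover $J_I$ up to a set of Hausdorff dimension at most $n-1-\beta$.
\end{proposition}

\begin{proof}
Let $\eps_1$ be small depending on $\delta$. For $\rho\le\eps_1^2$, let $Z_\rho$ be the set of points $x=(y_x,t_x)\in J_I$ with the following two properties. First,
\begin{equation}\label{eq:support}
u(y_x,t)\ge u(x)+p(t-t_x)\qquad(p\in I,\ |t-t_x|\le2\rho).
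\end{equation}
Second, in the cylinder of size $\rho$ centered at $x$, condition \eqref{eq:H} holds and $u$ is $\eps_1\rho$-flat on $B_\rho(y_x)\times I$. By \eqref{eq:horizontal}, each point of $J_I$ lies in $Z_\rho$ for all small $\rho$. So it suffices to treat a subset $Z\subset Z_\rho$ of diameter at most $\rho/2$.

Fix $x\in Z$ and use the cylinder centered at $x$. By \eqref{eq:support},
\begin{equation}\label{eq:zero}
m_p(y_{x'})=u(x')-pt_{x'}\quad(p\in I),\qquad\Theta_I(y_{x'})=0\qquad\text{for all }x'\in Z .
\end{equation}

\smallskip\noindent\emph{Step 1: flatness at all small scales.}
Put $r_j=\mu^j\rho$, $h_j=\eps_1\rho\,\mu^{(2-\sigma/2)j}$ and $e_j=(h_j/r_j)^\gamma$. Then $r_j^2\le\eps_1h_j$, and $\sum_je_j\le C\eps_1^\gamma\le\delta$. Since $\Theta_I(y_x)=0$, we may apply Lemma~\ref{lem:flat}(ii) repeatedly, shrinking the interval by $e_j$ at the $j$th step. By \eqref{eq:mu}, $u$ is $h_j$-flat on $B_{r_j}(y_x)\times I^\delta$ for every $j$. Hence there is $\bar r>0$, independent of $x\in Z$, such that
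\begin{equation}\label{eq:allscales}
u\text{ is $r^{2-\sigma}$-flat on }B_r(y_x)\times I^\delta\qquad(0<r\le \bar r).
\end{equation}
By \eqref{eq:zero} and \eqref{eq:allscales}, we have $|t_x-t_{x'}|\le C|y_x-y_{x'}|$ whenever $x'\in Z$ and $|y_x-y_{x'}|<\bar r$. So $Z$ is a Lipschitz graph over its projection $Z'\subset\R^{n-1}$.

\smallskip\noindent\emph{Step 2: a crease or a hole.}
Write $\Theta=\Theta_{I^{2\delta}}$. We may assume that $\bar r\le r_0(\delta)$. Suppose that, for some $r\le\bar r$,
\begin{equation}\label{eq:alternative}
\Theta\le\tfrac14c_*\delta(r/8)^2\qquad\text{in }B_{r/8}(y_x).
\end{equation}
Theorem~\ref{thm:eps} then gives a crease with interval $I^{4\delta}$. By \eqref{eq:zero}, it contains a neighborhood of $x$ in $Z$. Countably many creases therefore cover all such points $x$.

Let $Z^*$ be the set of the remaining points of $Z$. For $x\in Z^*$, condition \eqref{eq:alternative} fails for every $r\le\bar r$. Lemma~\ref{lem:flat}(i) and \eqref{eq:allscales} give
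\[
|\Theta(y)-\Theta(y')|\le Cr|y-y'|+4r^{2+\sigma}\qquad\text{in }B_{r/4}(y_x).
\]
For small $r$, it follows that $\Theta>0$ on a ball of radius $c\delta r$ inside $B_{r/4}(y_x)$. By \eqref{eq:zero}, this ball misses $Z'$. Thus the projection of $Z^*$ is porous with constant $c\delta$, and $\dim_\cH Z^*\le n-1-\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)]
For (i), apply Proposition~\ref{prop:porous} in countably many charts, with all rational $a$, $\delta$ and $I$, and use Lemma~\ref{lem:BV}.

For (ii), finitely many charts suffice, and in each of them the relevant horizontal jump points satisfy $p_+-p_-\ge4a'$ for some $a'>0$. Apply Proposition~\ref{prop:porous} with $a'$ in place of $a$, with $\delta=a'/4$, and with all rational intervals $I$ of length at least $3a'$. The exponent $\beta$ is the same for all these intervals.
\end{proof}

\section{Minimality of creases}\label{sec:minimal}

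\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
The statement is local, so after a shear we may assume that $\Sigma=\{t=\phi(y)\}$ with $|D\phi|<1/8$. By Lemma~\ref{lem:BV}, almost every point of $\Sigma$ is a jump point. By \eqref{eq:crease}, such a point is horizontal, with $D\lambda_0=D\phi$, and $[p_-,p_+]$ contains the interval of $\Sigma$.

Two creases through a point, in the same coordinates, coincide near that point if their intervals have a common interior slope $p$. Indeed, each of them is the graph of the strict minimizer of $u(y,t)-pt$. Proposition~\ref{prop:porous} and the theorems of Egorov and Lusin now show that almost every $x\in\Sigma$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every compact $I\subset(p_-,p_+)$, inequality \eqref{eq:crease} holds near $x$.
\item The functions $\phi$ and $\psi$ have second-order Taylor polynomials $\phi_2$ and $\psi_2$ at $x$.
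\item The point $x$ is a density point of a compact subset of $\Sigma$ on which $P_\pm$ are continuous and \eqref{eq:wedge} holds uniformly.
\end{enumerate}
Translate such a point to the origin, and define
\[
T(p):=\tr_{T_0\Sigma}W[\psi_2+p(t-\phi_2)](0).
\]
For smooth $\varphi$ one has $\tr_\Sigma\nabla^2\varphi=\Delta_\Sigma\varphi+H\varphi_\nu$. Hence $T(p)$ is the left side of \eqref{eq:roots}, with $X$ the normal derivative of $\psi_2+p(t-\phi_2)$. The values $p=p_\pm$ correspond to the two one-sided normal derivatives of $u$. So we must show that $T(p_\pm)=0$.

Let $p_-<p<p_+$. By (a) and (b), near the origin
\[
u\ge\psi_2+p(t-\phi_2)+c|t-\phi_2|-o(|y|^2)
\]
for some $c>0$. Thus $\psi_2+p(t-\phi_2)+K(t-\phi_2)^2-\eta|y|^2$ touches $u$ from below for all $K,\eta>0$. If $T(p)>0$, then taking $\eta$ small and $K$ large contradicts (Super). By continuity, $T(p_\pm)\le0$.

For the reverse inequality, use Section~\ref{sec:rescale} with $z=0$ and $h=r^2$, taking for $\ell,\lambda$ the affine parts of $\psi_2,\phi_2$. Call the rescaled function $U_r$. It satisfies $|U_r|\le C(1+|s|)$, with $C$ depending on the point. Let $\psi^\circ,\phi^\circ$ be the quadratic parts of $\psi_2,\phi_2$, and set
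\[
U_0(y,s):=\psi^\circ(y)+\max_{p\in[p_-,p_+]}p\,(s-\phi^\circ(y)).
\]
By (b) and (c), $U_r(\cdot,s)\to U_0(\cdot,s)$ in $L^1(B_1)$, locally uniformly in $s$. Apply Lemma~\ref{lem:mean}, and let $r\to0$ and then $b\to0$. This shows that $(U_r-U_0)_+\to0$ uniformly near $(0,1)$. Also $U_r(0,1)\to U_0(0,1)$.

Near $(0,1)$ we have $U_0=\psi^\circ+p_+(s-\phi^\circ)$. For $\eta>0$, the function $U_r-U_0-\eta(|y|^2+|s-1|^2)$ has local maximum points that tend to $(0,1)$. Lemma~\ref{lem:tests}(ii), with $\tau=1$ and $\theta=0$, gives in the limit
\[
T(p_+)=\cL(\psi^\circ-p_+\phi^\circ)+G(p_+)\ge-C\eta .
\]
Hence $T(p_+)\ge0$. The same argument at $(0,-1)$ gives $T(p_-)\ge0$.

Finally, the sum of the roots of \eqref{eq:roots} is $-2H/(n-1)$. This is the identity $H^++H^-=0$.
\end{proof}

\section{Further directions}\label{sec:further}

\subsection{Smoothness of creases}

By \eqref{eq:roots}, the mean curvature of a crease is $-\frac{n-1}2(u_\nu^++u_\nu^-)$. Higher regularity of the crease would therefore follow from regularity of the one-sided normal derivatives. Our iteration gives up a small part of the slope interval at each end, so it does not control these derivatives.

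\subsection{The size of the exceptional sets}

The dimension gain in Theorem~\ref{thm:main}(ii) comes from porosity and depends on the size of the jump. The natural guess is that the exceptional set has dimension at most $n-2$, like the boundary of a hypersurface. Two closer analogues of the results of \cite{Mooney,Hu} are also not proved here: that the full singular set has dimension at most $n-1$, and that $D^2u$ has no Cantor part.

\subsection{Higher order equations}

For the $\sigma_k$ equation, the operator along a jump is $\sigma_{k-1}$. It is linear only when $k=2$, and we used this linearity to interpolate supersolutions in \eqref{eq:strict}. We do not know whether thin valleys must collapse when $k\ge3$.

\begin{thebibliography}{MTW05}

\bibitem[AFP00]{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

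\bibitem[Caf98]{Caffarelli} L.~A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. \textbf{4} (1998), 383--402.

\bibitem[DN]{DN1} J.~A.~J. Duncan and L.~Nguyen, \emph{The $\sigma_k$-Loewner--Nirenberg problem on Riemannian manifolds for $k<\frac n2$}, Anal. PDE.

\bibitem[DN26]{DN2} J.~A.~J. Duncan and L.~Nguyen, \emph{Properties of hypersurface singular sets of solutions to the $\sigma_k$-Yamabe equation in the negative cone}, arXiv:2602.23190.

\bibitem[GT01]{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[GLN18]{GLN} M.~d.~M. Gonz\'alez, Y.~Y. Li and L.~Nguyen, \emph{Existence and uniqueness to a fully nonlinear version of the Loewner--Nirenberg problem}, Commun. Math. Stat. \textbf{6} (2018), 269--288.

\bibitem[GV03]{GV} M.~J. Gursky and J.~A. Viaclovsky, \emph{Fully nonlinear equations on Riemannian manifolds with negative curvature}, Indiana Univ. Math. J. \textbf{52} (2003), 399--419.

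\bibitem[Hu26]{Hu} X.~Hu, \emph{Sharp Hausdorff bounds for the interior singular set of convex $k$-Hessian solutions}, arXiv:2607.28988.

\bibitem[Ish95]{Ishii} H.~Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. \textbf{38} (1995), 101--120.

\bibitem[Kis78]{Kiselman} C.~O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. \textbf{49} (1978), 137--148.

\bibitem[LN21]{LN} Y.~Y. Li and L.~Nguyen, \emph{Solutions to the $\sigma_k$-Loewner--Nirenberg problem on annuli are locally Lipschitz and not differentiable}, J. Math. Study \textbf{54} (2021), 123--141.

\bibitem[LNX23]{LNX} Y.~Y. Li, L.~Nguyen and J.~Xiong, \emph{Regularity of viscosity solutions of the $\sigma_k$-Loewner--Nirenberg problem}, Proc. Lond. Math. Soc. \textbf{127} (2023), 1--34.

\bibitem[LW26]{LiWu} Z.~Li and K.~Wu, \emph{Interior Hessian estimates for the quadratic Hessian equation}, arXiv:2608.23233.

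\bibitem[Loe09]{Loeper} G.~Loeper, \emph{On the regularity of solutions of optimal transportation problems}, Acta Math. \textbf{202} (2009), 241--283.

\bibitem[MTW05]{MTW} X.-N. Ma, N.~S. Trudinger and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. \textbf{177} (2005), 151--183.

\bibitem[Moo15]{Mooney} C.~Mooney, \emph{Partial regularity for singular solutions to the Monge--Amp\`ere equation}, Comm. Pure Appl. Math. \textbf{68} (2015), 1066--1084.

\bibitem[Sav07]{Savin} O.~Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem[Wu26]{Wu} W.~Wu, \emph{Interior regularity for the $\sigma_k$-Loewner--Nirenberg problem on convex domains}, arXiv:2612.03766.

\end{thebibliography}

\end{document}
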